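\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Om}{\Omega}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hilb}{Hilb}

\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Hyperbolicity of Complete Intersection Varieties via Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of D. Brotbek's theorem on jet differentials, hyperbolicity and positivity of the cotangent bundle for complete intersections of high multidegree. First we show that one line bundle on the space of punctual subschemes of a generic complete intersection is ample. It is enough to check this on one example, and we take the example in characteristic $p$, where $p$-th powers are constant on small punctual subschemes. Then we deduce all five parts of the theorem. The argument also proves the conjectures of Debarre and Kobayashi in all sufficiently high degrees.
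\end{abstract}

\section{Introduction}

Cutting $\bP^N$ by generic hypersurfaces of high degree should produce varieties with many differential equations and no entire curve. Two conjectures made this precise. S. Kobayashi predicted that one such hypersurface is already hyperbolic, and O. Debarre \cite{Deb05} that the cotangent bundle is ample once there are at least $N/2$ of them. In \cite[Theorem 1.1]{Bro11}, D. Brotbek established five statements in this direction. His proof combines Segre class estimates on the Demailly--Semple tower, holomorphic Morse inequalities, slanted vector fields, and the degeneracy theorems of \cite{DMR10} and \cite{DT10}.

Both conjectures have since been proved. Debarre's is due to S.-Y. Xie \cite{Xie18} and to D. Brotbek and L. Darondeau \cite{BD18}. Kobayashi's is due to Y.-T. Siu \cite{Siu15} and D. Brotbek \cite{Bro17}; J.-P. Demailly \cite{Dem20} simplified the latter proof and Y. Deng \cite{Den20} extended it to complete intersections. Much better degree bounds are now available, see \cite{BK24} and, for almost every hypersurface of large dimension, \cite{GHX26}.

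Our purpose is to obtain all the qualitative statements from a single short argument. We prove the following.

\begin{theorem}\label{main}
Fix integers $n,c\geq 1$ and $a\geq 0$, and set $N=n+c$. There is an integer $d_0$ with the following property. Let $X\subset\bP^N_{\bC}$ be a smooth complete intersection of dimension $n$ and multidegree $(d_1,\dots,d_c)$, with $d_i\geq d_0$ for all $i$, and let $A$ be an ample line bundle on $X$.
\begin{enumerate}
\item\label{jet} For all $k\geq\lceil n/c\rceil$ and all $m\gg0$, one has $H^0(X,E_{k,m}\Om_X(-am)\otimes A^{-1})\neq0$.
\item\label{hyp} If $X$ is generic, it is Kobayashi hyperbolic.
\item\label{num} When $c\geq n$, the bundle $\Om_X(-a)$ is numerically positive.
\item\label{amp} When $c\geq n$ and $X$ is generic, the bundle $\Om_X(-a)$ is ample.
\end{enumerate}
\end{theorem}

Here \emph{generic} means that the equations lie in a nonempty Zariski open set. No relation between the $d_i$ is assumed. The case $a=0$ contains \cite[Theorem 1.1]{Bro11}. There, hyperbolicity is obtained for $2c\geq n$, and in place of statement \ref{amp} one has two of its consequences: $\Om_X$ is big and almost everywhere ample, and it is ample if $n=2$. The twist by $a$ covers the twisted forms of these statements. In particular, the (stable) base locus in the main result of \cite[\S4.3]{Bro11} is empty.

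The closest earlier argument is that of \cite{BD18} and \cite{Bro17}, and we owe it the general plan. One reduces to an example by openness of ampleness. One takes equations $G(x,x_0^r,\dots,x_N^r)$ with $r$ large, and treats the $r$-th powers as new variables $y$. A dimension count in the style of O. Benoist \cite{Ben11} then shows that a jet leaves only finitely many choices for $y$. In characteristic zero the derivatives of the $r$-th powers interfere with this plan, and those papers need rank estimates, a stratification by coordinate hyperplanes and Nakamaye's theorem. Higher jets require in addition the blow-up of a Wronskian ideal on the jet tower, and arbitrary multidegrees require Xie's product trick.

We make two changes, after which none of these steps is needed. The first is to take the example in characteristic $p$, with $p\mid r$. The $r$-th powers are then really constant along jets, and $y$ is controlled by a morphism which is finite everywhere and independent of $r$. (The underlying phenomenon is classical: the Gauss map of $\sum x_j^{p+1}=0$ is the Frobenius morphism.) The second is to give each equation its own variables $y$, which makes the degrees independent of each other. We use no earlier result on the hyperbolicity or positivity of complete intersections. Beyond standard algebraic geometry, we need only Brody's lemma for statement \ref{hyp} and, as in \cite{Bro11}, the Fulton--Lazarsfeld theorem for statement \ref{num}.

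Section \ref{punctual} contains the core of the proof. Statements \ref{hyp} and \ref{jet} are deduced in section \ref{jets}, and statements \ref{amp} and \ref{num} in section \ref{cotangent}. Section \ref{effective}, which is not needed for Theorem \ref{main}, makes $d_0$ explicit.

\section{Punctual Subschemes of Complete Intersections}\label{punctual}

\subsection{Notations and main result}

Fix $k\geq1$, and let $\Hilb$ be the Hilbert scheme of subschemes of length $k+1$ of $\bP^N$, which is projective over $\bZ$. Consider the closed subset
$$\Xi:=\{(x,\xi)\in\bP^N\times\Hilb\ :\ \xi\text{ is supported at }x\},$$
with its reduced structure. It carries tautological vector bundles $T_e$ of rank $k+1$, with fibre $H^0(\xi,\cO_\xi(e))$ at $(x,\xi)$. Writing line bundles on $\Xi$ additively, we set
$$H:=\mathrm{pr}_1^*\cO_{\bP^N}(1),\qquad W:=\det T_k,\qquad L:=W+H.$$
The bundle $W$ plays the role of the Wronskian bundle of \cite{Bro17}. For Hilbert schemes as compactifications of spaces of jets, see for instance \cite{Ber17}.

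Let $K$ be an algebraically closed field and $(x,\xi)\in\Xi(K)$. Since $\cO_\xi$ is local of length $k+1$, it is a quotient of $\cO_{\bP^N,x}/\fm_x^{k+1}$. In an affine chart, the polynomials of degree at most $k$ map isomorphically onto the latter ring. This has two consequences.
\begin{itemize}
\item For $e\geq k$, the forms of degree $e$ generate $T_e$.
\item The pair $(x,\xi)$ is determined by $x$ and the quotient $H^0(\bP^N,\cO(k))\to H^0(\xi,\cO_\xi(k))$. The resulting morphism from $\Xi_K$ to the product of $\bP^N$ and a Grassmannian is thus injective, hence finite. So $L$ is ample on $\Xi_K$.
\end{itemize}

Let $F=(F_1,\dots,F_c)$ be forms over $K$ of degrees $d_1,\dots,d_c$. Each $F_i$ gives a section of $T_{d_i}$, and we denote by $\Xi(F)\subset\Xi_K$ the common zero scheme of these sections. Its points are the pairs $(x,\xi)$ such that $\xi$ is a subscheme of $(F_1=\dots=F_c=0)$.

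\begin{theorem}\label{key}
Assume $c(k+1)\geq N$, and fix an integer $b\geq 0$. There is an integer $D$ such that, whenever $d_1,\dots,d_c\geq D$, the line bundle $W-bH$ is ample on $\Xi(F)$ for generic complex forms $F$ of these degrees.
\end{theorem}

\subsection{A finiteness lemma}

In this section a \emph{curve} is smooth, connected and projective. The degree of a morphism $y$ from a curve to a projective space is $\deg y:=\deg y^*\cO(1)$. The codimension estimate in the next proof is of the kind used in \cite{Ben11} and \cite{BD18}.

\begin{lemma}\label{finite}
Let $B$ be a projective $K$-scheme with an ample line bundle $L_B$. Let $E$ be a vector bundle of rank $\rho\geq m\geq 1$ on $B$, given as a quotient of $V\otimes\cO_B$ with $\dim V<\infty$. Let $\delta\geq\dim B$, and let $R$ be the space of forms of degree $\delta$ on $\bP^m$. Then there are $G\in V\otimes R$ and an integer $M\geq1$ such that every morphism $(\beta,y)$ from a curve to
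$$Y_G:=\{(z,y)\in B\times\bP^m\ :\ G(y)\in V\text{ maps to }0\text{ in }E_z\}$$
satisfies $\deg y\leq M\deg\beta^*L_B$.
\end{lemma}

\begin{proof}
It suffices to find $G$ such that $Y_G\to B$ has finite fibres. Indeed this morphism is then finite, the pullback of $L_B$ is ample, and so $L_B^{M}\boxtimes\cO(-1)$ is ample on $Y_G$ for some $M$.

Vanishing on an irreducible variety $Z\subset\bP^m$ of positive dimension imposes at least $\delta+1$ linear conditions on $R$. To see this, take linear forms $u,v$ with $u/v$ nonconstant on $Z$; the forms $u^iv^{\delta-i}$ are linearly independent on $Z$.

Suppose that $q_1,\dots,q_\rho\in R$ have infinitely many common zeros. Then for some $j\leq m$, the form $q_j$ vanishes on one of the finitely many components of positive dimension of $(q_1=\dots=q_{j-1}=0)$. By the previous paragraph, such tuples form a subset of codimension at least $\delta+1$ in $R^\rho$.

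For each $z\in B$ the linear map $V\otimes R\to E_z\otimes R\simeq R^\rho$ is onto. Hence the $G$ for which $Y_G$ has an infinite fibre over $z$ have codimension at least $\delta+1$. Since $\delta+1>\dim B$, the closed set of such pairs $(z,G)$ does not dominate $V\otimes R$.
\end{proof}

\subsection{Proof of Theorem \ref{key}}

Fix a prime $p>k$, let $K=\overline{\mathbb{F}}_p$, and fix $\delta\geq\max\{\dim\Xi_K,\,c(k+1)\}$. We view points of $\bP^{k+1}$ as lines in $K^{k+2}$. For $y=(y_0,\dots,y_{k+1})$ we write $y^{[r]}:=(y_0^r,\dots,y_{k+1}^r)$.

\medskip\noindent\emph{Step 1: choices independent of the degrees.}
For each of the finitely many integers $e$ with $k\leq e<k+p\delta^2$, apply Lemma \ref{finite} with $B=\Xi_K$, $E=T_e$, $m=k+1$, and $V$ the space of forms of degree $e$. We get polynomials $G_e(x,y)$ of bidegree $(e,\delta)$ on $\bP^N\times\bP^{k+1}$, and one constant $M_1$, such that for every curve $C$:
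\begin{itemize}
\item[(I)] if $(x,\xi):C\to\Xi_K$ and $y:C\to\bP^{k+1}$ satisfy $G_e(\,\cdot\,,y)|_\xi=0$ at each point of $C$, then $\deg y\leq M_1\,(L\cdot C)$.
\end{itemize}
Apply the lemma once more, with $B=(\bP^{k+1})^c$, $L_B=\cO(1,\dots,1)$, $m=N$ and $V=(K^{k+2})^c$. For $E$ take the bundle with fibre $\bigoplus_iK^{k+2}/y_i$ at $(y_1,\dots,y_c)$, whose rank is $c(k+1)\geq N$. We get vectors $g_1(x),\dots,g_c(x)$, each made of $k+2$ forms of degree $\delta$ on $\bP^N$, and a constant $M_2$, such that for every curve $C$:
\begin{itemize}
\item[(II)] if $x:C\to\bP^N$ and $y_1,\dots,y_c:C\to\bP^{k+1}$ satisfy $g_i(x)\in y_i$ for all $i$ at each point of $C$, then $\deg x\leq M_2\sum_i\deg y_i$.
\end{itemize}
Set
\begin{equation}\label{D}
D:=k+p\delta^2+2c(b+1)M_1M_2\,\delta^2.
\end{equation}

\noindent\emph{Step 2: the example.}
Let $d_1,\dots,d_c\geq D$. Dividing $d_i-k$ by $p\delta^2$, we write
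$$d_i=e_i+r_i\delta^2,\qquad k\leq e_i<k+p\delta^2,\qquad p\mid r_i.$$
Then $r_i\geq 2c(b+1)M_1M_2$. Define a form of degree $d_i$ by
$$F_i(x):=G_{e_i}\bigl(x,\,g_i(x)^{[r_i]}\bigr).$$
Let $(x,\xi)\in\Xi(K)$. Since $p\geq k+1$, every $u\in\cO_\xi$ satisfies $u^p-u(x)^p=(u-u(x))^p=0$. So, in an affine chart around $x$, the restriction of $g_i^{[r_i]}$ to $\xi$ is the constant vector $g_i(x)^{[r_i]}$. This gives
\begin{equation}\label{frob}
F_i|_\xi=G_{e_i}\bigl(\,\cdot\,,\,g_i(x)^{[r_i]}\bigr)\big|_\xi .
\end{equation}

\noindent\emph{Step 3: ampleness on the example.}
Let $(x,\xi):C\to\Xi(F)$ be a morphism from a curve. For each $i$ we construct $y_i:C\to\bP^{k+1}$ with
$$g_i(x)\in y_i\qquad\text{and}\qquad r_i\deg y_i\leq M_1\,(L\cdot C).$$
If the vector $g_i(x)$ vanishes identically on $C$, any constant map will do. Otherwise let $y_i$ be the morphism extending the rational map $[g_i(x)]$. By \eqref{frob} we have $G_{e_i}(\,\cdot\,,y_i^{[r_i]})|_\xi=0$ on a dense open subset of $C$, hence on all of $C$. As $y_i^{[r_i]}$ has degree $r_i\deg y_i$, the inequality follows from (I).

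Now (II) gives
$$H\cdot C=\deg x\leq M_1M_2\Bigl(\sum_i\frac1{r_i}\Bigr)(L\cdot C)\leq\frac{L\cdot C}{2(b+1)}.$$
Thus $L-2(b+1)H$ is nef on $\Xi(F)$. It follows that
$$2(W-bH)=L+\bigl(L-2(b+1)H\bigr)$$
is ample on $\Xi(F)$, being the sum of an ample and a nef line bundle.

\medskip\noindent\emph{Step 4: return to characteristic zero.}
We use openness of ampleness in the following form, which has no flatness or smoothness hypothesis.

\begin{thm}[{\cite[III, 4.7.1 and IV, 9.6.4]{EGA}}]
Let $Z\to S$ be a proper morphism of noetherian schemes and $\mathcal L$ a line bundle on $Z$. The set of $s\in S$ such that $\mathcal L$ is ample on the fibre $Z_s$ is open.
\end{thm}

Let $S$ be the affine space over $\bZ$ of all tuples of forms of degrees $d_1,\dots,d_c$. The schemes $\Xi(F)$ are the geometric fibres of a closed subscheme of $\Xi\times S$, which is proper over $S$. Ampleness is insensitive to field extensions, so by Step 3 the open subset of $S$ over which $W-bH$ is ample on the fibres is not empty. It therefore contains $(\Delta\neq0)$ for some nonzero polynomial $\Delta$ with integer coefficients. Every complex tuple $F$ with $\Delta(F)\neq0$ has the required property. \qed

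\begin{remark}
The example of Step 2 may be singular. We never need to know that it is smooth, or that it has the expected dimension.
\end{remark}

\section{Jet Differentials and Hyperbolicity}\label{jets}

From here on we work over $\bC$. We let $X=(F_1=\dots=F_c=0)$ be a smooth complete intersection of dimension $n$, and we set $\kappa:=\lceil n/c\rceil$. Note that $c(\kappa+1)\geq N$.

\subsection{From punctual subschemes to jet differentials}

Let $\pi:J_kX\to X$ be the bundle of $k$-jets of germs $f:(\bC,0)\to X$. A jet is \emph{regular} if $f'(0)\neq0$. Following \cite[\S6]{Dem97}, a section of $E_{k,m}\Om_X(j)$ is a holomorphic section $P$ of $\pi^*\cO_X(j)$ such that
\begin{equation}\label{inv}
P(f\circ\varphi)=\varphi'(0)^mP(f)
\end{equation}
for every germ of biholomorphism $\varphi$ of $(\bC,0)$. Taking $\varphi(t)=\lambda t$ shows that $P$ is then a polynomial of weight $m$ in $f'(0),\dots,f^{(k)}(0)$.

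\begin{proposition}\label{generate}
Fix $a\geq0$. Suppose that the $d_i$ are large enough, in terms of $n,c,a$, and that $X$ is generic. For every regular $\kappa$-jet $f_0$ there are $\mu\geq1$ and $P\in H^0(X,E_{\kappa,\mu}\Om_X(-a\mu-1))$ with $P(f_0)\neq0$.
\end{proposition}

\begin{proof}
Put $k=\kappa$, $w=k(k+1)/2$ and $b=(a+2)w+1$. By Theorem \ref{key} we may assume that $W-bH$ is ample on $\Xi(F)$.

A regular jet $f$ embeds $\operatorname{Spec}\bC[t]/(t^{k+1})$ in $X$, with some image $\xi_f$. This defines a morphism $\iota:f\mapsto(f(0),\xi_f)$ from the variety of regular jets to $\Xi(F)$. If $\sigma$ is a local frame of $\cO_X(k)$, then
$$\sigma\wedge t\sigma\wedge\dots\wedge t^k\sigma$$
is a local frame of $\iota^*W$. Replacing $\sigma$ by $u\sigma$ multiplies it by $u(f(0))^{k+1}$, so these frames identify $\iota^*W$ with $\pi^*\cO_X(2w)$. Replacing $f$ by $f\circ\varphi$ leaves $\iota(f)$ unchanged and replaces $t$ by $\varphi^{-1}(t)$, so it multiplies the frame by $\varphi'(0)^{-w}$.

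Choose $\ell\geq1$ and a section of $\ell(W-bH)$ on $\Xi(F)$ which does not vanish at $\iota(f_0)$. Its pullback $P$ is a section of $\pi^*\cO_X(-a\ell w-\ell)$ over the regular jets, and it satisfies \eqref{inv} with weight $\mu:=\ell w$.

This section extends to $J_kX$. If $n\geq2$, the nonregular jets have codimension $n\geq2$ and Hartogs' theorem applies. If $n=1$, then \eqref{inv} shows that in a local coordinate $P(f)=v(f(0))f'(0)^\mu$ with $v$ holomorphic. In both cases \eqref{inv} persists by continuity. It remains to multiply $P$ by a form of degree $\ell-1$ which does not vanish at $f_0(0)$.
\end{proof}

\subsection{Hyperbolicity}

We recall Brody's lemma.

\begin{thm}[\cite{Bro78}]
A compact complex manifold which is not Kobayashi hyperbolic contains a nonconstant entire curve with bounded derivative.
\end{thm}

For such curves it is well known that the vanishing theorem for jet differentials reduces to Liouville's theorem. We include the argument.

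\begin{proof}[Proof of statement \ref{hyp}]
Let $X$ be as in Proposition \ref{generate}, and suppose that $f:\bC\to X$ has bounded derivative and $f'(0)\neq0$. The proposition gives, after multiplication by a suitable form, a section $P$ of $E_{\kappa,\mu}\Om_X(-1)$ with $P(f)\neq0$. If $x_0,\dots,x_N$ are the homogeneous coordinates, each $x_jP$ is a holomorphic function on $J_\kappa X$.

The translates $f_s:=f(s+\cdot\,)$ form a normal family, so their $\kappa$-jets stay in a compact subset of $J_\kappa X$. The entire functions $s\mapsto(x_jP)(f_s)$ are therefore bounded, hence constant. But for $s$ near $0$ they are homogeneous coordinates of $f(s)$. This contradicts $f'(0)\neq0$.
\end{proof}

\subsection{Nonvanishing on every smooth complete intersection}

\begin{proof}[Proof of statement \ref{jet}]
Let $U$ be the irreducible variety of complex tuples $F$ defining a smooth complete intersection of the given multidegree. Let $U_\mu\subset U$ be the set where $E_{\kappa,\mu}\Om_X(-a\mu-1)$ has a nonzero section. These bundles fit into a vector bundle on the universal family, so $U_\mu$ is Zariski closed by semicontinuity. By Proposition \ref{generate}, the countable union $\bigcup_{\mu\geq1}U_\mu$ contains a nonempty open set. By Baire's theorem, $U_\mu=U$ for some $\mu$.

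Hence every smooth $X$ carries a nonzero section $P$ of $E_{\kappa,\mu}\Om_X(-a\mu-1)$. It also carries a nonzero section $\omega=x_idx_j-x_jdx_i$ of $\Om_X(2)$. Write $m=q\mu+s$ with $0\leq s<\mu$. Since $X$ is connected, $P^q\omega^s$ is a nonzero section of
$$E_{\kappa,m}\Om_X\bigl(-am-q+(a+2)s\bigr).$$
For $m\gg0$ we can multiply it by a nonzero section of $\cO_X(q-(a+2)s)\otimes A^{-1}$. Finally, $E_{\kappa,m}\Om_X\subset E_{k,m}\Om_X$ for every $k\geq\kappa$.
\end{proof}

\section{The Cotangent Bundle}\label{cotangent}

In this section $c\geq n$, so Theorem \ref{key} applies with $k=1$.

\subsection{Ampleness}

\begin{proof}[Proof of statement \ref{amp}]
Let $\pi:\bP(\Om_X)\to X$ be the bundle of tangent directions. A tangent direction at $x$ is a subscheme of length two supported at $x$, so we have an injective, hence finite, morphism $\iota:\bP(\Om_X)\to\Xi(F)$. Evaluation at $x$ gives an exact sequence
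$$0\to\cO_{\bP(\Om_X)}(1)\otimes\pi^*\cO_X(1)\to\iota^*T_1\to\pi^*\cO_X(1)\to0 .$$
Therefore $\iota^*(W-(a+2)H)=\cO_{\bP(\Om_X)}(1)\otimes\pi^*\cO_X(-a)$. By Theorem \ref{key} with $b=a+2$, this line bundle is ample when the $d_i$ are large and $X$ is generic.
\end{proof}

\subsection{Numerical positivity}

For a partition $\lambda$, let $\Delta_\lambda(E):=\det(c_{\lambda_i+j-i}(E))$ be the corresponding Schur class. A vector bundle $E$ of rank $n$ on $X$ is \emph{numerically positive} if $\int_Y\Delta_\lambda(E)>0$ for every subvariety $Y\subset X$ and every partition $\lambda$ of $\dim Y$.

\begin{thm}[\cite{FL83}]
An ample vector bundle of rank $n$ on a projective variety of dimension $n$ is numerically positive.
\end{thm}

\begin{proof}[Proof of statement \ref{num}]
Let $h$ be the hyperplane class. The Euler and conormal sequences give
$$c(\Om_X(-a))=\frac{(1-(a+1)h)^{N+1}}{(1-ah)\prod_i(1-(d_i+a)h)}.$$
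So for $|\lambda|\leq n$ we have $\Delta_\lambda(\Om_X(-a))=\gamma_\lambda h^{|\lambda|}$, where the integer $\gamma_\lambda$ depends only on $\lambda$, $N$, $a$ and the multidegree. On a generic $X$, statement \ref{amp} and the theorem above, applied to a linear section of dimension $|\lambda|$, give $\gamma_\lambda>0$. On an arbitrary smooth $X$ we then get $\int_Y\Delta_\lambda(\Om_X(-a))=\gamma_\lambda\deg Y>0$.
\end{proof}

The proof of Theorem \ref{main} is now complete.

\section{An Effective Bound}\label{effective}

We end by computing admissible constants. In Lemma \ref{finite} one can choose $G$ so that
\begin{equation}\label{eff}
\deg y\leq\delta^{\rho-1}\deg\beta^*E .
\end{equation}
Indeed, embedding $\bP^m$ linearly in $\bP^\rho$ reduces us to the case $m=\rho$. Take $G$ with $Y_G$ finite over $B$. It defines a section of $\beta^*E\boxtimes\cO(\delta)$ on $C\times\bP^\rho$ whose zero scheme is finite over $C$. The top Chern class of this bundle is thus represented by an effective $1$-cycle containing the graph of $y$. Intersecting with the hyperplane class of $\bP^\rho$, which is nef, gives \eqref{eff}.

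So we may take $M_2=\delta^{c(k+1)-1}$. Next, multiplication by a general form $u$ of degree $e-k$ is a map $T_k\to T_e$ whose determinant is locally $u(x)^{k+1}$. As $W$ and $H$ are nef, we get for $k\leq e<k+p\delta^2$
$$\deg T_e|_C=W\cdot C+(k+1)(e-k)\,H\cdot C\leq(k+1)p\delta^2\,(L\cdot C).$$
So we may take $M_1=(k+1)p\delta^{k+2}$, and \eqref{D} becomes
$$D=k+p\delta^2+2c(b+1)(k+1)\,p\,\delta^{(c+1)(k+1)+2}.$$
In an affine chart, $\xi$ is determined by the $N$ matrices of multiplication by the coordinates in a basis of $\cO_\xi$. Hence $\dim\Xi_K\leq N(k+1)^2$, and $\delta=N(k+1)^2$ is admissible. We can also choose $p\leq2k$.

Theorem \ref{main} holds with $d_0$ equal to this $D$, for $k=\kappa$ and $b=(a+2)\kappa(\kappa+1)/2+1$. Since $(c+1)(\kappa+1)\leq2N$, this gives $d_0\leq(a+1)N^{O(N)}$.

\begin{remark}
This bound is crude. In particular we do not recover the numerical refinement $d_i\geq\frac{8N+2}{N-3}$ for surfaces, which is given in \cite{Bro11} as a complement to the main theorem.
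\end{remark}

\begin{thebibliography}{DMR10}

\bibitem[Ben11]{Ben11} O. Benoist, \emph{Le th\'eor\`eme de Bertini en famille}, Bull. Soc. Math. France 139 (2011).

\bibitem[B\'er17]{Ber17} G. B\'erczi, \emph{Tautological integrals on curvilinear Hilbert schemes}, Geom. Topol. 21 (2017).

\bibitem[BK24]{BK24} G. B\'erczi and F. Kirwan, \emph{Non-reductive geometric invariant theory and hyperbolicity}, Invent. Math. 235 (2024).

\bibitem[Brd78]{Bro78} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978).

\bibitem[Bro11]{Bro11} D. Brotbek, \emph{Hyperbolicity related problems for complete intersection varieties}, arXiv:1101.3394; Compos. Math. 150 (2014). We follow the numbering of the 2011 preprint.

\bibitem[Bro17]{Bro17} D. Brotbek, \emph{On the hyperbolicity of general hypersurfaces}, Publ. Math. IH\'ES 126 (2017).

\bibitem[BD18]{BD18} D. Brotbek and L. Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. 212 (2018).

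\bibitem[Deb05]{Deb05} O. Debarre, \emph{Varieties with ample cotangent bundle}, Compos. Math. 141 (2005).

\bibitem[Dem97]{Dem97} J.-P. Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem[Dem20]{Dem20} J.-P. Demailly, \emph{Recent results on the Kobayashi and Green--Griffiths--Lang conjectures}, Jpn. J. Math. 15 (2020).

\bibitem[Den20]{Den20} Y. Deng, \emph{On the Diverio--Trapani conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[DMR10]{DMR10} S. Diverio, J. Merker and E. Rousseau, \emph{Effective algebraic degeneracy}, Invent. Math. 180 (2010).

\bibitem[DT10]{DT10} S. Diverio and S. Trapani, \emph{A remark on the codimension of the Green--Griffiths locus of generic projective hypersurfaces of high degree}, J. Reine Angew. Math. 649 (2010).

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique} III$_1$ and IV$_3$, Publ. Math. IH\'ES 11 (1961) and 28 (1966).

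\bibitem[FL83]{FL83} W. Fulton and R. Lazarsfeld, \emph{Positive polynomials for ample vector bundles}, Ann. of Math. 118 (1983).

\bibitem[GHX26]{GHX26} B. Guo, L. Hou and S.-Y. Xie, \emph{Kobayashi hyperbolicity conjecture}, arXiv:2612.13488.

\bibitem[Siu15]{Siu15} Y.-T. Siu, \emph{Hyperbolicity of generic high-degree hypersurfaces in complex projective space}, Invent. Math. 202 (2015).

\bibitem[Xie18]{Xie18} S.-Y. Xie, \emph{On the ampleness of the cotangent bundles of complete intersections}, Invent. Math. 212 (2018).

\end{thebibliography}

\end{document}
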